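\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\begin{document}

\title[Unitary representations of $B_n$]{Unitary representations of Braid Group $B_n$ of exponential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, for every $C,$ the unitary representations of $B_n$ of dimension at most $C^n$ are described, as $n\to\infty,$ by unitary modular tensor categories and scalar phases.
\end{abstract}

\maketitle

\section{Introduction}

The classification of the irreducible complex representations of the braid group $B_n$ has proceeded by dimension. Formanek \cite{Formanek} treated the dimensions below $n,$ and dimension $n$ was settled in \cite{S} and \cite{FLSV}. Sysoeva \cite{S2} showed that dimension $n+1$ does not occur for $n\geqslant 10.$ For {\it unitary} representations and large $n,$ Larsen and Rowell \cite{LarsenRowell} excluded all dimensions from $n+1$ to $2n-9.$

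The representations used in knot theory and in physics are much larger. Those of Jones \cite{Jones87}, and those coming from modular tensor categories or from solutions of the Yang--Baxter equation, have dimension exponential in $n.$ It is natural to ask whether there is any other source of representations of this size.

For the symmetric groups, large representations are described through the limits of their normalized characters, by the theorems of Thoma \cite{Thoma} and Vershik and Kerov \cite{VK}. For braid groups, results of this kind are known when additional relations are imposed. Ocneanu and Wenzl determined the positive Markov traces on the Hecke algebras (see \cite{Wenzl}), and Lechner, Pennig and Wood \cite{LPW} classified the involutive unitary $R$-matrices. General structural results were obtained by Gohm and K\"ostler \cite{GK} and, for $R$-matrices, by Conti and Lechner \cite{CL}. I am not aware of a classification that assumes only an exponential bound on the dimension.

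This paper gives one for unitary representations. Let $X_1,X_2,\dots$ be simple objects of a unitary braided tensor category, of dimensions $d_i,$ and let $w_i>0$ satisfy $\sum d_iw_i=1.$ For $\beta\in B_k$ put
$$\tau_{X,w}(\beta)=\sum_c w_{c_1}\cdots w_{c_k}\,J(\widehat\beta,c).\leqno(1.1)$$
Here $c$ runs over the colorings of the $k$ strings that are constant on the components of the closure $\widehat\beta,$ and $J$ is the link invariant of the category. Our main result (Theorem 6.1) has three parts.

{\it
(a) Every limit of normalized characters of unitary representations of $B_n$ of dimension at most $(C+o(1))^n,$ $n\to\infty,$ is an average of characters $\tau_{X,w}$ with $\sum d_iw_i\log(1/w_i)\leqslant\log C.$

(b) Every such $\tau_{X,w}$ is the limit of normalized characters of irreducible unitary representations satisfying this bound.

(c) On any finite set of colors, $J$ comes from a unitary modular tensor category, up to scalar phases at the crossings.}

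Part (c) is a statement about categories, and may be of separate interest. The category in (a) usually has infinitely many simple objects. We prove that every finitely generated unitary braided tensor category has a braided functor to a modular category twisted by phases (The Reduction Theorem, Theorem 3.4). This is a braided counterpart of the Doplicher--Roberts theorem \cite{DR}. It implies that the dimension of every object of every unitary braided tensor category is a cyclotomic integer.

We give two further applications. Theorem 6.3 describes all positive Markov traces with non-zero parameter, with no relation imposed on the generators. Theorem 6.4 shows that every unitary $R$-matrix comes from a weakly integral fusion category. This reduces the conjectures of Rowell and Wang \cite{RW} and of Galindo and Rowell \cite{GR} to the property F conjecture of Naidu and Rowell \cite{NR}.

The classification is asymptotic: it describes the restrictions to a fixed $B_k$ as $n\to\infty,$ and does not list the representations of a given $B_n.$ Unitarity is used throughout.

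Section 2 contains the notations and the results that we quote. The Reduction Theorem is proven in section 3. In section 4 we convert the bound on the dimension into a bound on entropy, and in section 5 we build a category from a character. The main theorem and its applications are collected in section 6.

\section{Notations and Preliminary Results}

Let $\sigma_1,\dots,\sigma_{n-1}$ be the standard generators of $B_n,$ and let $B_\infty=\bigcup B_n.$ Let $\varphi$ be the shift $\sigma_i\mapsto\sigma_{i+1},$ and let $u_m=\sigma_1\cdots\sigma_m,$ $u_0=1.$ Then
$$\varphi(\beta)=u_m\beta u_m^{-1}\quad\text{for }\beta\in B_m.\leqno(2.1)$$
The same holds with $\sigma_1^{-1}\cdots\sigma_m^{-1}$ in place of $u_m.$

A {\bf character} of $B_\infty$ is a positive definite class function $\tau$ with $\tau(1)=1.$ Under pointwise convergence the characters form a compact metrizable convex set. So every character is an {\bf average} $\int\omega\,d\nu(\omega),$ where $\nu$ is a probability measure on the extremal characters.

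Let $\tau$ be extremal. Its GNS representation generates a factor $M$ with faithful normal trace $\tau$ and norm $\|x\|_2=\tau(x^*x)^{1/2}.$ We use the same letter for a braid and for its image in $M.$ By (2.1), $\varphi$ extends to a trace-preserving endomorphism of $M.$ Let $\Phi$ be its adjoint, that is, $\varphi^{-1}$ composed with the conditional expectation onto $\varphi(M).$ Thus
$$\tau(\Phi(x)y)=\tau(x\varphi(y)),\qquad \Phi(\varphi(y)x\varphi(y'))=y\Phi(x)y'.$$
Let $N_k\subseteq M$ be the von Neumann algebra generated by $B_k,$ and put
$$A_k=M\cap\varphi^k(M)',\qquad t=\Phi(\sigma_1).$$
Then $N_k\subseteq A_k\subseteq A_{k+1},$ $\varphi(A_k)\subseteq A_{k+1}$ and $\Phi(A_{k+1})\subseteq A_k.$ The operator $t$ is the statistics parameter of quantum field theory \cite{FRS}. The next two lemmas are of a well-known type; compare \cite{GK}, \cite{GK2} and \cite{CL}.

{\bf Lemma 2.1.} Let $\tau$ be an extremal character.

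(a) For $a\in A_k$ and $x\in M$ we have $\tau(a\varphi^k(x))=\tau(a)\tau(x).$

(b) For $a\in A_k$ we have $\varphi(a)=u_kau_k^{-1}.$ For $a\in A_1,$ conjugation by a braid permutes $a,\varphi(a),\varphi^2(a),\dots$ according to the permutation of the braid.

(c) For $a\in A_1$ we have $\Phi(a\sigma_1)=\Phi(\sigma_1a)=at=ta.$ In particular, $t$ is a normal element of $A_1.$

\begin{proof}
(a) $\Phi^k(a)$ lies in the center $A_0$ of $M,$ so it equals $\tau(a).$

(b) By (2.1) and density, $u_mxu_m^{-1}\to\varphi(x)$ in $\|\cdot\|_2$ for all $x\in M.$ An element of $A_k$ commutes with $\sigma_i$ for $i>k,$ which gives the formula. For $a\in A_1,$ the two versions of (2.1) give $\varphi(a)=\sigma_1a\sigma_1^{-1}=\sigma_1^{-1}a\sigma_1.$ So $\sigma_i$ exchanges $\varphi^{i-1}(a)$ and $\varphi^i(a).$ It commutes with the other terms.

(c) Since $a$ commutes with $\varphi(M),$ we have $\Phi(ax)=\Phi(xa)$ for all $x.$ Hence $at=\Phi(\varphi(a)\sigma_1)=\Phi(\sigma_1a)=\Phi(a\sigma_1)=\Phi(\sigma_1\varphi(a))=ta.$
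\end{proof}

{\bf Lemma 2.2.} A character $\tau$ is extremal if and only if $\tau(\beta\varphi^k(\gamma))=\tau(\beta)\tau(\gamma)$ for all $k,$ $\beta\in B_k$ and $\gamma\in B_\infty.$

\begin{proof}
One direction is Lemma 2.1(a). If $\tau=\int\omega\,d\nu$ has this property, then $\int|\omega(\beta)|^2d\nu=\tau(\beta\varphi^k(\beta^{-1}))=|\tau(\beta)|^2,$ so $\nu$ is a point mass.
\end{proof}

A {\bf unitary braided category} is a $C^*$-tensor category with simple unit $\one,$ conjugates $\bar X,$ direct sums and subobjects, and a unitary braiding $b_{X,Y}.$ It is {\bf finitely generated} if every simple object is a summand of a tensor power of one fixed object. We write $Y\subseteq X$ if $Y$ is a summand of $X,$ and $X^k$ for the tensor powers.

We use the following standard facts (see \cite{LR}, \cite{Mueger}, \cite{Turaev}). Such a category is semisimple, with finite-dimensional morphism spaces. The standard solutions of the conjugate equations are those for which the left and right traces agree. They give a faithful positive trace $\tr$ and dimensions $d_X=\tr(1_X),$ with $d_X\geqslant 1$ for $X\neq 0.$ The partial trace $\theta_X$ of $b_{X,X}$ is unitary and is a ribbon twist. So there is an invariant $J$ of framed oriented links colored by objects.

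By a {\bf functor} we mean a unitary braided tensor functor. Changing a standard solution by a positive $a\in\End(X)$ multiplies the partial trace of $b_{X,X}$ by $a^{\pm2}.$ Hence functors preserve standard solutions, and with them $\tr,$ $d,$ $\theta$ and $J.$

Let $m_{Y,W}=b_{W,Y}b_{Y,W},$ and let $S(Y,W)=\tr(m_{Y,W})/(d_Yd_W).$ Then:

(S1) $S(Y,W)=S(W,Y)=\overline{S(\bar Y,W)},$ and $|S(Y,W)|\leqslant 1.$

(S2) $d_WS(Y,W)$ is additive in $W.$ If $Y$ is simple, then $S(Y,W\otimes W')=S(Y,W)S(Y,W').$

(S3) $m_{U\otimes V,W}$ is the product of a unitary conjugate of $m_{U,W}\otimes 1_V$ and of $1_U\otimes m_{V,W}.$

An object $Y$ is {\bf transparent} if $m_{Y,W}=1$ for all $W.$ It is a {\bf transparent boson} if, in addition, $\theta_Y=1.$ We call the category {\bf reduced} if $\one$ is its only simple transparent boson.

{\bf Theorem 2.3} (M\"uger \cite{Mueger}, based on \cite{DR}). For a finitely generated unitary braided category $\C$ there are a unitary braided category $\C^\sharp$ and a functor $F:\C\to\C^\sharp$ with the following properties. Every simple object of $\C^\sharp$ is a summand of some $F(Y),$ and $F$ sends each transparent boson to a multiple of $\one.$

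This is the crossed product of $\C$ by its subcategory of transparent bosons. That subcategory may have infinitely many simple objects.

{\bf Lemma 2.4.} The category $\C^\sharp$ is finitely generated and reduced.

\begin{proof}
The first claim is clear. Let $Z\subseteq F(Y)$ be a simple transparent boson, with $Y$ simple. Then $\theta_Y=1.$ The partial trace of $m_{Y,W}$ over $W$ is the scalar $d_WS(Y,W).$ Applying $F$ and restricting to $Z,$ we get $S(Y,W)=1,$ so $m_{Y,W}=1.$ Thus $Y$ is a transparent boson, and $Z\cong\one.$
\end{proof}

{\bf Definition 2.5.} A {\bf weighted family} $(X,w)$ is a finite or countable family of simple objects $X_i$ of a unitary braided category (repetitions are allowed), with numbers $w_i>0$ such that $\sum d_iw_i=1,$ where $d_i=d_{X_i}.$ We define $\tau_{X,w}$ by (1.1), using the blackboard framing, and put
$$h(X,w)=\sum_i d_iw_i\log(1/w_i).$$

For a coloring $c=(c_1,\dots,c_k)$ let $w_c=\prod w_{c_j}$ and $X_c=\bigotimes X_{c_j}.$ A {\bf type} is an $S_k$-orbit $O$ of colorings. The weight $w_O=w_c$ does not depend on $c\in O,$ and $B_k$ acts unitarily on $X_O=\bigoplus_{c\in O}X_c.$ In these terms,
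$$\tau_{X,w}(\beta)=\sum_O w_O\tr(\beta|X_O).\leqno(2.2)$$
So $\tau_{X,w}$ is a positive definite class function on $B_k.$ An additional trivial string contributes the factor $\sum d_iw_i=1,$ and $J$ is multiplicative on split links. By Lemma 2.2, $\tau_{X,w}$ is an extremal character of $B_\infty.$

{\bf Definition 2.6.} Let $\D$ be a unitary modular tensor category; in particular, it has finitely many simple objects. Let $L$ be a free abelian group of finite rank with a real symmetric bilinear form $\kappa.$ We denote by $\D[L,\kappa]$ the category of $L$-graded objects of $\D$ with finite support, in which the braiding of objects of degrees $x$ and $y$ is multiplied by $\exp(i\kappa(x,y)).$

The simple objects of $\D[L,\kappa]$ are pairs $(Y,x).$ Their link invariant is that of $\D,$ multiplied by $\exp(\pm i\kappa(x,y))$ for every crossing.

\section{The Reduction Theorem}

In this section we prove that every finitely generated unitary braided category has a functor to some $\D[L,\kappa].$ The plan is modelled on the proof of Jordan's theorem on finite linear groups. An object whose monodromy is close to the identity is shown to be invertible, and such objects are produced by compactness.

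Longo and Roberts \cite{LR} proved that unitary braided categories are amenable. We need a quantitative form of this fact. For an object $X$ of dimension $d$ and a simple object $Y,$ put
$$\mu_k(Y)=\dim\Hom(Y,X^k)\,d_Y/d^k.$$
This is a probability distribution on the simple objects.

{\bf Lemma 3.1.} For $k\geqslant 1,$
$$s_k:=\sum_Y\mu_k(Y)\log\frac{d_Y^2}{\mu_k(Y)}\leqslant(d^2-1)\log(3k).$$
Consequently, $\sum_Y\mu_k(Y)\log d_Y=O(\log k)$ and
$$\dim\End(X^k)\geqslant d^{2k}(3k)^{1-d^2}.$$

\begin{proof}
1) Number the factors of $\bar X\otimes X^k$ by $0,1,\dots,k,$ and let $\langle\cdot\rangle$ be the normalized trace on its endomorphisms. The group $B_k$ acts on the factors $1,\dots,k.$ Let $e$ be the projection in the factors $0,1$ onto the standard copy of $\one.$ Its normalized partial trace over the factor $0$ is $d^{-2}.$ Put
$$g_j=\sigma_{j-1}\cdots\sigma_1,\qquad e_j=g_jeg_j^{-1},\qquad 1\leqslant j\leqslant k.$$
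For $i<j$ we have $g_i^{-1}g_j=g_j\varphi(g_i)^{-1}=x\sigma_1y,$ where $x$ and $y$ are words in $\sigma_2,\sigma_3,\dots$ and so commute with $e.$ Also $e\sigma_1e=d^{-1}e\otimes\theta_X,$ and $\theta_X$ is unitary. Therefore
$$\langle e_ie_j\rangle=\langle e\sigma_1e\sigma_1^{-1}\rangle=d^{-4}\qquad(i\neq j).$$
It follows that $v=\frac{d^2}{k}\sum_je_j-1$ satisfies $\langle v^2\rangle=(d^2-1)/k.$

2) For simple $Y$ and $Z,$ let $p_{YZ}$ be the product of the $Y$-isotypic projection of the factors $1,\dots,k$ and the $Z$-isotypic projection of the whole object. These projections are orthogonal, sum to $1,$ and commute with $B_k.$ Put $N=\dim\Hom(Y,X\otimes Z).$ Then
$$P(Y,Z):=\langle p_{YZ}\rangle=\mu_k(Y)\frac{Nd_Z}{d\,d_Y}.$$
On the range of $e,$ the $Z$-isotypic projection of the whole object equals that of the factors $2,\dots,k.$ Taking the partial trace over the factor $0,$ we get
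$$Q(Y,Z):=d^2\langle ep_{YZ}\rangle=\mu_{k-1}(Z)\frac{Nd_Y}{d\,d_Z}.$$
The marginals of $Q$ are $\mu_k$ and $\mu_{k-1}.$ So $s_k-s_{k-1}=\sum Q\log(Q/P).$

3) Since $p_{YZ}$ commutes with $B_k,$ we have $Q-P=\langle vp_{YZ}\rangle.$ By $\log x\leqslant x-1$ and Bessel's inequality,
$$s_k-s_{k-1}\leqslant\sum\frac{(Q-P)^2}{P}\leqslant\langle v^2\rangle=\frac{d^2-1}{k}.$$
As $s_0=0,$ the bound on $s_k$ follows. Finally, $\sum\mu_k(Y)\log d_Y\leqslant s_k/2,$ and by Jensen's inequality
$$\frac{\dim\End(X^k)}{d^{2k}}=\sum_Y\mu_k(Y)\frac{\mu_k(Y)}{d_Y^2}\geqslant\exp(-s_k).$$
\end{proof}

In the next two statements, $\C$ is finitely generated and reduced. We choose a generating object $X$ with $X\cong\bar X$ and $\one\subseteq X,$ and put $d=d_X.$ Then $S(Z,X)$ is real, and $S(Z,X)\geqslant-1+2/d$ for all $Z.$ An object $W$ is transparent if and only if $m_{W,X}=1.$

{\bf Lemma 3.2.} There is $\delta>0$ such that every simple object $Z$ with $S(Z,X)\geqslant 1-\delta$ is invertible.

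\begin{proof}
1) If $Z'\subseteq Z\otimes X$ is simple, then $Z\subseteq Z'\otimes\bar X,$ so $d_{Z'}\geqslant d_Z/d.$ Thus every non-zero projection in $\End(Z\otimes X)$ has trace at least $d_Z/d.$ On the other hand,
$$\tr\big((m_{Z,X}-1)^*(m_{Z,X}-1)\big)=2d_Zd\,(1-S(Z,X))\leqslant 2d_Zd\,\delta.$$
Hence $\|m_{Z,X}-1\|\leqslant d\sqrt{2\delta}$ in the operator norm. By (S1) the same holds for $\bar Z.$ By (S3),
$$\|m_{W,X}-1\|\leqslant 2d\sqrt{2\delta}\quad\text{for all }W\subseteq\bar Z\otimes Z.\leqno(3.1)$$

2) A transparent simple $W\subseteq\bar Z\otimes Z$ is trivial. Indeed, $Z\subseteq Z\otimes W,$ and the twist of $Z\otimes W$ is the scalar $\theta_Z\theta_W.$ So $\theta_W=1,$ and $\C$ is reduced.

3) The object $X\otimes\bar X$ has finitely many simple summands. Choose $\delta$ so small that the inequality in (3.1) fails for each of them that is not transparent. By 2), the only common simple summand of $\bar Z\otimes Z$ and $X\otimes\bar X$ is then $\one.$ For a simple $X'\subseteq X$ this gives
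$$\dim\End(Z\otimes X')=\dim\Hom(\bar Z\otimes Z,X'\otimes\bar X')=1.$$
So $m_{Z,X'}$ is a scalar, and so is $m_{\bar Z,X'}.$ By (S3), $m_{\bar Z\otimes Z,X'}$ is a scalar. It equals $1,$ because $\one\subseteq\bar Z\otimes Z.$ Thus $\bar Z\otimes Z$ is transparent, and $\bar Z\otimes Z\cong\one$ by 2).
\end{proof}

{\bf Theorem 3.3.} Let $\C$ be a finitely generated reduced unitary braided category. The group $G$ of its invertible objects is finitely generated, and has finitely many orbits on the simple objects.

\begin{proof}
Take $\delta<\min(1,2/d)$ as in Lemma 3.2. Since $X\cong\bar X,$ we have $\mu_{2k}(\one)=\dim\End(X^k)/d^{2k}.$ By Lemma 3.1 we can fix $k$ such that
$$\varepsilon:=\mu_{2k}(\one)/2\geqslant(1-\delta)^{2k}.$$
Let $Y,Y'$ be simple, and suppose that $|S(Y,W)-S(Y',W)|\leqslant\varepsilon$ for all simple $W\subseteq X^{2k}.$ By (S1) and (S2), the real number $S(Y\otimes\bar Y',X^{2k})$ equals
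$$\sum_W\mu_{2k}(W)S(Y,W)\overline{S(Y',W)}\geqslant\sum_W\mu_{2k}(W)|S(Y,W)|^2-\varepsilon\geqslant\varepsilon.$$
The same number is a weighted average of the numbers $S(Z,X)^{2k}$ over the simple $Z\subseteq Y\otimes\bar Y'.$ So one such $Z$ has $|S(Z,X)|\geqslant 1-\delta.$ As $\delta<2/d,$ the sign is positive. By Lemma 3.2, $Z$ is invertible, and therefore $Y\cong Z\otimes Y'.$

The vectors $(S(Y,W))_{W\subseteq X^{2k}}$ lie in a fixed compact polydisc. Hence there are finitely many orbits.

Let $Y_1=\one,Y_2,\dots,Y_r$ represent the orbits. Write each simple summand of each $X\otimes Y_i$ as $a\otimes Y_j,$ and let $G'$ be generated by these finitely many $a\in G.$ By induction on tensor powers of $X,$ every simple object is $a\otimes Y_j$ with $a\in G'.$ For an invertible object we must have $j=1.$ So $G=G'.$
\end{proof}

{\bf Theorem 3.4 (The Reduction Theorem).} Every finitely generated unitary braided category has a functor to a category $\D[L,\kappa],$ where $\D$ is a unitary modular tensor category.

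\begin{proof}
By Lemma 2.4 we may assume that the category $\C$ is reduced. Let $G$ be as in Theorem 3.3, and let $G_0\subseteq G$ be a free abelian subgroup of finite index.

1) For $a\in G$ and simple $Y,$ the operator $m_{a,Y}$ is a scalar $\chi_Y(a).$ By (S3), $\chi_Y$ is a character of $G,$ and $\chi_Z=\chi_Y\chi_{Y'}$ for simple $Z\subseteq Y\otimes Y'.$ We claim:
\begin{center}
$(*)$ if $m_{a,a'}=1$ for all $a'\in G_0,$\\ then a positive power of $a$ is a transparent boson.
\end{center}
Indeed, $\chi_Y(a)$ then depends only on the $G_0$-orbit of $Y.$ These values form a finite multiplicatively closed set, so some $a^N$ is transparent. The twist is multiplicative on transparent invertible objects and takes the values $\pm1$ on them. So $a^{2N}$ is a transparent boson. This argument applies to any unitary braiding on $\C.$

2) The characters $\chi_Y$ form a finitely generated abelian group. Let $L$ be its quotient by torsion, and let $\deg Y$ be the class of $\chi_Y.$ This is a grading of $\C.$ Since $\C$ is reduced, $(*)$ shows that $\deg$ is injective on $G_0.$ Choosing values on a basis of $G_0,$ we find a real symmetric bilinear form $\kappa$ on $L$ with
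$$m_{a,a'}=\exp(2i\kappa(\deg a,\deg a'))\quad\text{for }a,a'\in G_0.$$

3) Let $\C'$ be the category $\C$ with the braiding
$$b'_{Y,Z}=\exp(-i\kappa(\deg Y,\deg Z))\,b_{Y,Z}.$$
In $\C'$ the monodromy between elements of $G_0$ is trivial. By $(*),$ a subgroup $G_1\subseteq G_0$ of finite index consists of transparent bosons of $\C'.$

Let $F:\C'\to(\C')^\sharp$ be given by Theorem 2.3. Then $F(a\otimes Y)\cong F(Y)$ for $a\in G_1.$ As $G_1$ has finitely many orbits on the simple objects, $(\C')^\sharp$ has finitely many simple objects. Its braiding embeds it in its unitary Drinfeld center $\D,$ which is modular \cite{Mueger2}.

Send an object $Y$ of degree $x$ to $F(Y)$ placed in degree $x.$ This restores the original braiding, and defines a functor $\C\to\D[L,\kappa].$
\end{proof}

{\bf Corollary 3.5.} The dimension of any object of any unitary braided category is the dimension of an object of a unitary modular tensor category. In particular, it is a cyclotomic integer.

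\begin{proof}
Apply Theorem 3.4 to the subcategory generated by the object and its conjugate. Dimensions in a fusion category are cyclotomic integers \cite{ENO}.
\end{proof}

\section{Dimension and Entropy}

In this section we find what a bound on the dimension says about a limit character.

{\bf Definition 4.1.} For a von Neumann algebra $A$ with a normalized trace $\tau,$ let $H(A)$ be the supremum of $-\sum\tau(p_i)\log\tau(p_i)$ over the finite partitions of $1$ into projections of $A.$ An extremal character has {\bf growth at most $C$} if $H(N_k)\leqslant k\log C$ for all $k.$

If $H(A)<\infty,$ then $A$ has no diffuse part, so it is a countable direct sum of matrix algebras. In this case $H(A)$ is the von Neumann entropy of the density matrix of $\tau.$

{\bf Lemma 4.2.} Let $\rho_j$ be unitary representations of $B_{n_j},$ where $n_j\to\infty$ and $\limsup(\dim\rho_j)^{1/n_j}\leqslant C.$ Suppose that their normalized characters $\tau_j$ converge pointwise to $\tau=\int\omega\,d\nu.$ Then $\nu$-almost every $\omega$ has growth at most $C.$

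\begin{proof}
Fix a self-adjoint $a\in\mathbb{C}[B_k],$ and let $m=\lfloor n_j/k\rfloor.$ The elements $\varphi^{ik}(a),$ $0\leqslant i<m,$ commute. Every permutation of them is induced by conjugation in $B_{n_j}.$ So the set of their joint eigenvalues in $\rho_j$ is invariant under $S_m.$

Choose a vector uniformly at random from a joint eigenbasis, and let $\xi_j$ be the empirical distribution of its $m$ eigenvalues. This is a random probability measure on a fixed compact interval. For polynomials $f_1,\dots,f_r,$
$$\mathbb{E}\prod_{l=1}^r\int f_l\,d\xi_j=\tau_j\Big(\prod_{l=1}^r\varphi^{(l-1)k}(f_l(a))\Big)+O(1/m).$$
By Lemma 2.2 this tends to $\int\prod_l\omega(f_l(a))\,d\nu.$ So $\xi_j$ converges in law to the spectral distribution $\xi_\omega$ of $a$ under a $\nu$-random $\omega.$

Cut the real line into $r$ intervals whose endpoints are not atoms of $\int\xi_\omega\,d\nu.$ Let $H'(\xi)$ be the Shannon entropy of the masses that $\xi$ gives to these intervals. By the usual bound for multinomial coefficients, the $S_m$-orbit of the chosen joint eigenvalue has at least $(m+1)^{-r}\exp(mH'(\xi_j))$ elements. It has at most $\dim\rho_j$ elements. So $H'(\xi_j)\leqslant k\log C+o(1),$ uniformly in the chosen vector. As $H'$ is almost surely continuous at $\xi_\omega,$ we get $H'(\xi_\omega)\leqslant k\log C$ almost surely.

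For almost every $\omega$ this holds simultaneously for all $k,$ all self-adjoint $a\in\mathbb{Q}(i)[B_k],$ and all endpoints in a countable dense set. Given a partition $p_1,\dots,p_r$ in $N_k,$ approximate $\sum lp_l$ in $\|\cdot\|_2$ by such elements $a.$ Their spectral distributions converge to that of $\sum lp_l.$ Cutting near the half-integers, we see that the partition has entropy at most $k\log C.$
\end{proof}

For the rest of this section, $\tau$ is an extremal character of growth at most $C.$ The next lemma is a case of the Kolmogorov--Sinai theorem of Connes and St\o rmer \cite{CS}. Since $N_k$ may be infinite-dimensional, we give a direct proof, using Nayak's argument \cite{Nayak}.

{\bf Lemma 4.3.} $H(A_k)\leqslant k\log C$ for all $k.$

\begin{proof}
Let $\{p_s\}$ be a finite partition in $A_k,$ of entropy $H_0,$ and let $\varepsilon>0.$ For large $\ell,$ the conditional expectations $\widetilde p_s$ of the $p_s$ onto $N_\ell$ satisfy $\sum_s\tau(p_s\widetilde p_s)\geqslant 1-\varepsilon.$ They are positive and sum to $1.$

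For a word $\mathbf{s}=(s_0,\dots,s_{m-1}),$ let $p_{\mathbf{s}}=\prod_j\varphi^{jk}(p_{s_j}),$ a product of commuting projections. Choose $\mathbf{s}$ with probability $\tau(p_{\mathbf{s}}).$ By Lemma 2.1(a) its letters are independent. Attach to $\mathbf{s}$ the state $\tau(p_{\mathbf{s}}\,\cdot)/\tau(p_{\mathbf{s}})$ on $N=N_{mk+\ell}.$ The average of these states is $\tau.$

The measurement $\{\varphi^{jk}(\widetilde p_s)\}_s$ lies in $N,$ and its outcome $o_j$ equals $s_j$ with probability at least $1-\varepsilon.$ By Fano's inequality, the conditional entropy of $s_j$ given $o_j$ is at most some $\eta(\varepsilon),$ which is independent of $m$ and tends to $0$ with $\varepsilon.$

Let $E_j\geqslant 0$ be the expected von Neumann entropy of the average state conditioned on $s_0,\dots,s_{j-1}.$ Holevo's inequality \cite{Holevo} bounds $E_j-E_{j+1}$ from below by the mutual information of $s_j$ and $o_j$ given $s_0,\dots,s_{j-1}.$ This is at least $H_0-\eta(\varepsilon).$ Hence$$m(H_0-\eta(\varepsilon))\leqslant E_0=H(N)\leqslant(mk+\ell)\log C.$$
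Let $m\to\infty,$ and then $\varepsilon\to 0.$
\end{proof}

For a non-zero projection $p\in A_1,$ put $p^{[s]}=p\,\varphi(p)\cdots\varphi^{s-1}(p).$ Let $H_s(p)$ be the entropy of $p^{[s]}A_sp^{[s]}$ with its normalized trace, and let $h(p)=\liminf H_s(p)/s.$

{\bf Lemma 4.4.} For orthogonal non-zero projections $p_1,\dots,p_r\in A_1,$
$$\sum_i\tau(p_i)\Big(\log\frac1{\tau(p_i)}+h(p_i)\Big)\leqslant\log C.$$

\begin{proof}
All terms are non-negative, so we may assume $\sum p_i=1.$ The projections $\prod_j\varphi^{j-1}(p_{c_j}),$ $c\in\{1,\dots,r\}^k,$ form a partition in $A_k.$ Suppose that $i$ occurs $k_i$ times in $c.$ By Lemma 2.1(b), the projection of $c$ is conjugate under $B_k$ to $\prod_i\varphi^{k_1+\dots+k_{i-1}}(p_i^{[k_i]}).$ We can subdivide it by using partitions of the $p_i^{[k_i]}$ in $A_{k_i}.$ After the shifts, these commute and are independent by Lemma 2.1(a). Therefore
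$$H(A_k)\geqslant k\sum_i\tau(p_i)\log\frac1{\tau(p_i)}+\sum_i\mathbb{E}\,H_{k_i}(p_i),$$
where $k_i$ is binomial with parameters $k$ and $\tau(p_i).$ Divide by $k,$ and apply Lemma 4.3 and the law of large numbers.
\end{proof}

The use of $s!$ permutation braids in the next proof is adapted from Etingof and Penneys \cite{EP}.

{\bf Lemma 4.5.} The operator $t$ has pure point spectrum and trivial kernel.

\begin{proof}
By Lemma 4.3, $A_1$ is a direct sum of matrix algebras, so the normal operator $t$ has pure point spectrum. Suppose that its kernel projection $p\in A_1$ is not zero. By Lemma 2.1, $p^{[s]}$ commutes with $B_s,$ and $\Phi(p\sigma_1)=0.$

1) Define a family $\mathcal{P}_s$ of $s!$ braids in $B_s$ by $\mathcal{P}_1=\{1\}$ and
$$\mathcal{P}_s=\{\varphi(T)u_j:\ T\in\mathcal{P}_{s-1},\ 0\leqslant j<s\}.$$
We claim that $\tau(p^{[s]}\beta\beta'^{-1})=0$ for different members $\beta=\varphi(T)u_j$ and $\beta'=\varphi(T')u_{j'}.$ If $j=j',$ the trace is $\tau(p)\tau(p^{[s-1]}TT'^{-1}),$ and we use induction. If $j>j',$ then by (2.1)
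$$u_ju_{j'}^{-1}=\varphi(u_{j'}^{-1})\,\sigma_1\,\varphi(u_{j-1}).$$
So $\beta\beta'^{-1}=\varphi(x)\sigma_1\varphi(y),$ and the trace is $\tau(p^{[s-1]}x\,\Phi(p\sigma_1)\,y)=0.$ The case $j<j'$ follows by taking adjoints.

2) Thus $A=p^{[s]}A_sp^{[s]},$ with its normalized trace $\tau',$ contains $s!$ orthonormal unitaries. Let $z$ be the central projection onto those matrix summands of $A$ whose minimal projections have trace at least $\delta=(2/s!)^{1/2}.$ Then $\dim zA\leqslant\delta^{-2}.$ Projecting the orthonormal unitaries to $zA,$ we obtain $s!\,\tau'(z)\leqslant\dim zA,$ so $\tau'(z)\leqslant 1/2.$ Therefore
$$H_s(p)\geqslant\tfrac12\log(1/\delta)=\tfrac14\log(s!/2).$$
So $h(p)=\infty,$ a contradiction with Lemma 4.4.
\end{proof}

\section{The Category of a Character}

In this section $\tau$ is an extremal character satisfying the following condition:

\begin{center}
($\bigstar$)\quad $t$ has pure point spectrum and trivial kernel.
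\end{center}

We first construct a link invariant, and then a category of tangles. The passage from a link invariant to a category is that of Turaev and Wenzl \cite{TW}. What has to be proven here is its positivity.

Let $\Lambda$ be the set of eigenvalues of $t,$ which we use as colors, and let $p_\lambda\in A_1$ be the spectral projections. For $c\in\Lambda^k$ put
$$w_\lambda=|\lambda|,\quad d_\lambda=\tau(p_\lambda)/w_\lambda,\quad w_c=\prod_jw_{c_j},\quad p_c=\prod_j\varphi^{j-1}(p_{c_j}).$$
Then $\sum d_\lambda w_\lambda=1.$ By Lemma 2.1(b), for $\beta\in B_k$ we have $\tau(\beta p_c)=0$ unless $c$ is constant on the components of $\widehat\beta.$

{\bf Lemma 5.1.} There is an invariant $J$ of framed oriented $\Lambda$-colored links such that $\tau(\beta p_c)=w_cJ(\widehat\beta,c).$ It is multiplicative on split links, and its value on the unknot of color $\lambda$ is $d_\lambda.$

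\begin{proof}
The number $\tau(\beta p_c)/w_c$ is invariant under conjugation of colored braids. Consider the stabilization $\sigma_1\varphi(\beta),$ with the coloring $(\lambda,c),$ where $\lambda=c_1.$ By Lemma 2.1(c),
$$\tau\big(\sigma_1\varphi(\beta)\,p_\lambda\varphi(p_c)\big)=\tau\big(\Phi(\sigma_1p_\lambda)\beta p_c\big)=\lambda\,\tau(\beta p_c).$$
For $\sigma_1^{-1}\varphi(\beta)$ the factor is $\bar\lambda.$ So stabilization multiplies our number by $(\lambda/|\lambda|)^{\pm1},$ while it changes the framing of the stabilized component by $\pm1.$

Markov's theorem \cite{Birman} applies to colored links, since its proof follows each component through an isotopy. It gives the invariant $J.$ The remaining claims follow from Lemma 2.1(a) and the definitions.
\end{proof}

Let $\mathcal{T}$ be the category of linear combinations of framed oriented $\Lambda$-colored tangles. For a tangle $f,$ let $f^*$ be its reflection in a horizontal plane, with the orientations reversed, and extend $*$ antilinearly. Then $\beta^*=\beta^{-1}$ for braids. For an endomorphism $f$ put $\tr f=J(\widehat f).$ By Lemma 5.1, $\tr f^*=\overline{\tr f}.$ We regard $c\in\Lambda^k$ as an object with all strings oriented upward.

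{\bf Lemma 5.2.} For $c\in\Lambda^k$ there is a unital $*$-homomorphism
$$\Psi:\End_{\mathcal{T}}(c)\to p_cA_kp_c$$
such that $\tau(\Psi(f))=w_c\tr f.$

\begin{proof}
By Alexander's argument, a tangle $f:c\to c$ is obtained from a braid $\beta\in B_{s+k},$ with a coloring $(c',c),$ by closing its first $s$ strings on the left. (Framings are adjusted by stabilizations.) Choose such a presentation, and put
$$\Psi(f)=w_{c'}^{-1}\,\Phi^s(\beta p_{(c',c)})\in p_cA_kp_c.$$
We claim that, for any tangles and any presentations,
$$\tau\big(\Psi(f_1)\cdots\Psi(f_r)\big)=w_c\tr(f_1\cdots f_r).\leqno(5.1)$$

For $m\geqslant k,$ let $g_m\in B_{s+m}$ be the positive crossing of a block of $s$ strings with a block of $m$ strings such that $g_m\gamma g_m^{-1}=\varphi^s(\gamma)$ for $\gamma\in B_m.$ Then $\tau(g_m^{-1}xg_m\gamma)=\tau(\Phi^s(x)\gamma)$ for $\gamma\in B_m.$ So $g_m^{-1}xg_m\to\Phi^s(x)$ weakly, for every $x\in M.$

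Therefore $\Psi(f)$ is the weak limit of the elements $w_{c'}^{-1}g_m^{-1}\beta p_{(c',c)}g_m.$ In the braid $g_m^{-1}\beta g_m,$ the $s$ auxiliary strings have been carried across the others to the positions $m+1,\dots,m+s.$ Closing these positions on the right gives the tangle $f$ together with $m-k$ trivial strings.

The left side of (5.1) is thus an iterated limit of traces of products of $r$ such elements. In this limit we may assume that the $r$ blocks of auxiliary positions are disjoint. Close the strings of such a product one at a time, starting from the right. The result is the closure of $f_1\cdots f_r,$ together with split unknots at the unused positions. We evaluate the trace by Lemma 5.1, summing over the colors of the unused positions. Each of them contributes $\sum d_\lambda w_\lambda=1,$ and the weights of the auxiliary strings cancel. This proves (5.1).

The adjoint of $\Psi(f)$ is the value of $\Psi(f^*)$ given by $\beta^{-1}.$ Consider the difference of two values of $\Psi(f),$ or the difference $\Psi(f)\Psi(g)-\Psi(fg).$ By (5.1), the square of its norm $\|\cdot\|_2$ is a sum of four terms which cancel. So $\Psi$ is well defined and multiplicative.
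\end{proof}

{\bf Theorem 5.3.} Under the condition ($\bigstar$), there is a unitary braided category with objects $X_\lambda$ of dimensions $d_\lambda$ whose link invariant is $J.$ Consequently $\tau=\tau_{X,w},$ where the family consists of the simple summands of the $X_\lambda,$ each taken with the weight $w_\lambda.$

\begin{proof}
1) The form $\tr(g^*f)$ is positive semidefinite on every morphism space of $\mathcal{T}.$ Indeed, the form is preserved when we compose with a braid, and when we bend an outermost end from the top to the bottom or back. In a tangle, the numbers of incoming and outgoing ends of each color agree. So these operations reduce any non-zero morphism space to some $\End_{\mathcal{T}}(c).$ There $w_c\tr(f^*f)=\|\Psi(f)\|_2^2$ by Lemma 5.2.

2) The null spaces of these forms consist of the $f$ with $\tr(gf)=0$ for all $g.$ They form a tensor ideal which is closed under $*.$ Pass to the quotient. There $\End(\one)=\mathbb{C},$ because $J$ is multiplicative.

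If $f_1,\dots,f_N\in\Hom(\one,W)$ are orthonormal, then $P=\sum f_if_i^*$ is a projection of trace $N.$ So
$$0\leqslant\tr\big((1-P)^*(1-P)\big)=\tr(1_W)-N.$$
Hence all morphism spaces are finite-dimensional. The endomorphism algebras of direct sums of objects have faithful positive traces, so they are $C^*$-algebras.

3) Adjoining direct sums and subobjects, we obtain a unitary braided category. The cups solve the conjugate equations. The left and right closures of a tangle are isotopic, so these solutions are standard. Let $X_\lambda$ be the upward string of color $\lambda.$ Then the link invariant of these objects is $J.$ Finally,
$$\tau(\beta)=\sum_c\tau(\beta p_c)=\sum_cw_cJ(\widehat\beta,c),$$
and $J$ is additive in the color of each component.
\end{proof}

{\bf Theorem 5.4.} Every extremal character of growth at most $C$ equals $\tau_{X,w}$ for a weighted family with $h(X,w)\leqslant\log C.$

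\begin{proof}
By Lemma 4.5 the condition ($\bigstar$) holds, so Theorem 5.3 applies. The homomorphism $\Psi$ vanishes on the null space. So it embeds $\End(X_\lambda^s)$ in $p_\lambda^{[s]}A_sp_\lambda^{[s]},$ preserving the normalized traces. By Lemma 3.1 for $X=X_\lambda,$
$$H_s(p_\lambda)\geqslant\sum_Y\mu_s(Y)\log\frac{d_\lambda^s}{d_Y}=s\log d_\lambda-O(\log s).$$
Thus $h(p_\lambda)\geqslant\log d_\lambda.$ Since $\tau(p_\lambda)=d_\lambda w_\lambda,$ Lemma 4.4 bounds every finite part of the sum $h(X,w)=\sum_\lambda d_\lambda w_\lambda\log(1/w_\lambda)$ by $\log C.$
\end{proof}

\section{The Main Theorem}

We now put the previous sections together. Note that any sequence of normalized characters of unitary representations of $B_{n_j},$ $n_j\to\infty,$ has a subsequence which converges pointwise on $B_\infty.$

{\bf Theorem 6.1.} Let $C\geqslant 1.$

(a) Let $\rho_j$ be unitary representations of $B_{n_j},$ where $n_j\to\infty$ and $\limsup(\dim\rho_j)^{1/n_j}\leqslant C.$ Then every pointwise limit of their normalized characters is an average of characters $\tau_{X,w}$ with $h(X,w)\leqslant\log C.$

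(b) Conversely, let $h(X,w)\leqslant\log C.$ Then $\tau_{X,w}$ is the limit of the normalized characters of {\it irreducible} unitary representations $\rho_n$ of $B_n$ with $\limsup(\dim\rho_n)^{1/n}\leqslant C.$

(c) Any finitely many members of a weighted family have the same link invariant as some objects of a category $\D[L,\kappa].$ If the family is finite, then
$$\tau_{X,w}(\beta)=\sum_c w'_c\,J_{\D}(\widehat\beta,c)\prod_{\text{crossings}}q_{ij}^{\pm1}\leqno(6.1)$$
for a finite weighted family $(Y,w')$ in a unitary modular tensor category $\D$ and a symmetric matrix with entries $|q_{ij}|=1.$ Here $i,j$ are the colors at a crossing, and the exponent is its sign.

\begin{proof}
(a) follows from Lemma 4.2 and Theorem 5.4.

(b) By (2.2), the restriction of $\tau=\tau_{X,w}$ to $B_n$ is a convex combination of the normalized characters of the irreducible constituents of the spaces $\Hom(Y,X_O).$ Choose a constituent $\rho_n$ at random according to these coefficients.

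Its type $O$ has probability $w_Od_{X_O}.$ So it is distributed as the type of $n$ independent colors with law $(d_iw_i).$ Also $\dim\rho_n\leqslant d_{X_O}\leqslant 1/w_O.$ By the law of large numbers, $n^{-1}\log(1/w_O)\to h(X,w)$ in probability.

Extend the normalized character of $\rho_n$ by zero to $B_\infty.$ Any weak limit of the laws of these functions is a probability measure on the characters of $B_\infty$ with barycenter $\tau.$ As $\tau$ is extremal, it is the point mass at $\tau.$ So the characters converge to $\tau$ in probability, and we can choose $\rho_n$ with both required properties.

(c) Apply Theorem 3.4 to the subcategory generated by the given objects and their conjugates. For a finite family, split the images into simple summands $(Y_i,x_i),$ keep the weights, and put $q_{ij}=\exp(\sqrt{-1}\,\kappa(x_i,x_j)).$
\end{proof}

{\bf Remark.} The exponential bound cannot be relaxed. Take the representations of $S_n$ whose Young diagrams have $r$ nearly equal rows, where $r\to\infty$ arbitrarily slowly. They have dimension at most $r^n,$ and their normalized characters tend to the regular character of $S_\infty$ (see \cite{VK}). This character vanishes on $\sigma_1^{-1}\sigma_2,$ whereas $\tau_{X,w}(\sigma_1^{-1}\sigma_2)=\sum d_iw_i^3>0.$

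{\bf Corollary 6.2.} If $C<2,$ then each family in Theorem 6.1(a) has a member with $d_iw_i>1/2$ and $d_i=2\cos(\pi/\ell)\leqslant C,$ for an integer $\ell\geqslant 3.$ If $C<\sqrt2,$ this member is invertible.

\begin{proof}
The number $h(X,w)$ is an average of the numbers $\log(1/w_i).$ So some $i$ has $d_i\leqslant 1/w_i\leqslant C.$ Dimensions below $2$ have the stated form by the theorem of Jones \cite{Jones83}; see also \cite{LR}.
\end{proof}

A {\bf positive Markov trace} with parameter $z$ is a character $\tau$ such that $\tau(\beta\sigma_k)=z\tau(\beta)$ for all $k$ and all $\beta\in B_k.$ For these no assumption on the growth is needed.

{\bf Theorem 6.3.} Every positive Markov trace with $z\neq 0$ is an average of characters $\beta\mapsto|z|^kJ(\widehat\beta),$ $\beta\in B_k,$ where $J$ is the link invariant of an object of dimension $1/|z|$ in a category $\D[L,\kappa].$ In particular, $1/|z|$ is a cyclotomic integer.

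\begin{proof}
Write $\tau=\int\omega\,d\nu.$ By Lemma 2.1(c), the operator $t$ of an extremal $\omega$ satisfies $\omega(t)=\omega(\sigma_1)$ and $\omega(t^*t)=\omega(t^*\sigma_1)=\omega(\sigma_1^{-1}\sigma_2).$ Since $\tau(\sigma_1)=z$ and $\tau(\sigma_1^{-1}\sigma_2)=|z|^2,$ we get $\int\|t-z\|_2^2\,d\nu=0.$ So $t=z$ for almost every $\omega.$ Now apply Theorem 5.3, Theorem 3.4 and Corollary 3.5.
\end{proof}

Let $V$ be a finite-dimensional Hilbert space, and let $R$ be a unitary operator on $V\otimes V$ satisfying the braid relation. It defines representations $\rho_R$ of $B_n$ on $V^{\otimes n},$ and a character $\tau_R$ of $B_\infty.$ It is conjectured in \cite{GR} that $\rho_R(B_n)$ is always virtually abelian, and in \cite{RW} that it is finite when $R$ has finite order.

A unitary fusion category is {\bf weakly integral} if $d_Y^2\in\mathbb{Z}$ for all simple $Y.$ A braided fusion category has {\bf property F} if every $B_n$ has finite image in $\End(Y^n),$ for every object $Y.$ The conjecture of \cite{NR} asserts that the two conditions are equivalent.

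{\bf Theorem 6.4.} For every unitary $R$-matrix, $\tau_R$ has the form (6.1), with objects $Y_i$ which generate a weakly integral fusion category. If that category has property F, then $\rho_R(B_n)$ is virtually abelian for all $n,$ and it is finite when $R$ has finite order.

\begin{proof}
1) By Lemma 2.2, $\tau_R$ is extremal, and it has growth at most $\dim V.$ The algebra $M$ lies in the tracial infinite tensor product of copies of $\End(V),$ and $\varphi$ is the shift.

We check that $A_k\subseteq\End(V^{\otimes k});$ compare \cite{CL}. Let $x\in A_k,$ and let $x_m$ be its conditional expectation onto $\End(V^{\otimes m}).$ By Lemma 2.1(b), $\varphi(x_m)=u_kx_{m+1}u_k^{-1}$ for $m\geqslant k.$ So $\|x_m\|_2$ is constant for $m\geqslant k,$ and $x=x_k.$

Thus $\Lambda$ is finite, and (6.1) holds by Theorems 5.4 and 6.1(c). Moreover, all projections in $A_k$ have rational traces.

2) Let $Y\subseteq X_\lambda^k$ be simple. By 1) and Lemma 5.2, the numbers $w_\lambda^kd_Y$ and $w_\lambda d_\lambda$ are rational. Hence so is $d_Y/d_\lambda^k.$

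All dimensions of objects of $\D$ are algebraic integers in one real abelian number field $K.$ They are Perron--Frobenius eigenvalues of integer matrices, so $|g(d_Y)|\leqslant d_Y$ for $g\in\mathrm{Gal}(K/\mathbb{Q})$ (see \cite{ENO}). Taking the norm of $d_Y,$ we obtain
$$1\leqslant d_Y^{[K:\mathbb{Q}]}\prod_g\left|\frac{g(d_\lambda)}{d_\lambda}\right|^k.$$
By Lemma 3.1 we can choose $Y$ with $\log d_Y=O(\log k).$ So $|g(d_\lambda)|=d_\lambda$ for all $g.$ The same equality then holds for every tensor product of the $X_\lambda$ and their conjugates. By the triangle inequality it holds for every simple summand $Y'$ of the image of such a product in $\D.$ Thus $d_{Y'}^2$ is a rational algebraic integer, and the $Y_i$ generate a weakly integral category.

3) Assume property F. The pure braids that act trivially on $(\bigoplus Y_i)^n$ in $\D$ form a subgroup $\Gamma\subseteq B_n$ of finite index. In $\D[L,\kappa],$ the group $\Gamma$ acts on each tensor product of the $(Y_i,x_i)$ by scalars, which are monomials in the $q_{ij}^{\pm1}.$ By (2.2), a braid lies in the kernel of $\rho_R$ exactly when it acts trivially on the direct sum of these products, since both conditions say that $\tau_R(\beta)=1.$ So $\rho_R(\Gamma)$ is abelian.

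If $R$ has finite order, then some positive even power of $\sigma_1$ acts trivially both in $\D$ and in $\D[L,\kappa].$ So the $q_{ij}$ are roots of unity, and $\rho_R(\Gamma)$ is finite.
\end{proof}

\end{document}
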